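\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ve}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\prt}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\bP}{\mathbb P}
\newcommand{\Bb}{\overline B}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Singular Limits of 3D Stratified Flow on the Sphere]{Singular Limits of the Three-Dimensional\\ Boussinesq Equations on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boussinesq equations, rotating sphere, singular limit, uniform bounds, commuting operator, resonances, long-time existence}
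\subjclass[2020]{35B25, 35Q35, 35Q86, 35R01, 76B70, 76U60}

\begin{document}

\begin{abstract}
Solutions of the three-dimensional inviscid Boussinesq equations over a rotating sphere, or over any positively curved surface of revolution, are shown to be bounded in $H^3$ uniformly as the Rossby and Froude numbers tend to zero at a fixed ratio. The data may be ill prepared and the stratification may vary with height. The bound holds if the buoyancy frequency everywhere exceeds twice the rotation rate, and fails if it is smaller somewhere. The solutions are asymptotic to a stationary zonal flow plus fast waves. For almost every value of two parameters, their lifespan is asymptotically at least that of a two-dimensional problem. On a generic surface it tends to infinity for data of any size.
\end{abstract}

\maketitle

\section{Introduction}

We prove here that the three-dimensional inviscid Boussinesq equations for a rapidly rotating, strongly stratified layer of fluid covering a planet have classical solutions on a time interval independent of the Rossby and Froude numbers. No balance condition is placed on the initial data. For a constant Coriolis parameter such a result is the starting point of the averaging theory of Embid and Majda \cite{EM} and of the long-time existence theory of Babin, Mahalov and Nicolaenko \cite{BMN}; see \cite{BLT,DMX} for recent work in that setting. Bourgeois and Beale \cite{BB} treated well-prepared data and a Coriolis parameter whose relative variation is of the order of the Rossby number. On a whole planet, however, the Coriolis parameter varies at order one and changes sign. Differentiating the equations then produces large terms, and the usual energy estimate gives an existence time that shrinks to zero. A stratification that depends on height causes the same difficulty even without rotation \cite{DLS,Fr}.

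The variation of the Coriolis parameter has been handled for two-dimensional models: the equatorial shallow water equations \cite{DM1,DM2,DMS,GS1}, the Euler equations on the sphere and on surfaces of revolution \cite{CM,Ta}, and most recently the shallow water equations on the sphere \cite{CS}. In three dimensions, weak limits of viscous homogeneous flows with variable rotation were identified in \cite{GS2}. To our knowledge, uniform existence for a three-dimensional inviscid model of a global atmosphere has remained open.

Our method is the one used by Cheng and Schochet \cite{CS}, following \cite{DMS}: the Laplacian is replaced in the energy estimates by a second-order operator that commutes exactly with the large operator. Their operator cannot be applied to each vertical mode in turn. Their ratio of Froude to Rossby number would be unbounded, and the vertical structure of a nonhydrostatic mode depends on its frequency. The operator found here is the sum of two parts. One comes from the classical pseudomomentum \cite{Ri,Sh}. The other comes from the conserved quantity $Q_1$ in \eqref{eq:Q1}, which we have not seen elsewhere. That quantity is conserved for an arbitrary Coriolis parameter and stratification, and it is nonnegative when the buoyancy frequency exceeds the Coriolis frequency. We also show that uniform bounds are false when the opposite strict inequality holds anywhere.

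Since the commuting operator has compact resolvent, the large operator has a complete set of smooth eigenfunctions. A commuting operator was used for the same purpose in rotating ellipsoids in \cite{CV}. The filtering method of \cite{Sc} then gives the limit for ill-prepared data. The waves do not change the zonal part of that limit, which is a rigorous form of the non-acceleration principle of \cite{CD}.

Finally, we show that for almost every value of two physical parameters all three-wave resonances involving a height-dependent mode are absent. This gives long-time existence in the spirit of \cite{BMN}. On a generic surface of revolution it holds for all data. On the round sphere it holds for data of any size whose vertical mean is zonal. For other data on the round sphere we reduce the question to a two-dimensional one, which we do not settle.

The theorems are stated in Section~\ref{sec:results}. The commuting operator is constructed in Section~\ref{sec:operators}. Uniform bounds are treated in Section~\ref{sec:unif}, convergence in Section~\ref{sec:conv}, and long-time existence in Section~\ref{sec:long}. An appendix collects the standard facts that are used.

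\section{Equations and Theorems}\label{sec:results}

Let $S$ be the sphere with a smooth rotationally symmetric metric of positive curvature $\kappa$. In terms of the longitude $\phi$ and the Mercator coordinate $y\in\mathbb R$ the metric is
\begin{equation}\label{eq:metric}
\rho(y)^2(d\phi^2+dy^2),\qquad \rho=e^{\chi}\operatorname{sech}y,
\end{equation}
where $\chi$ is a smooth function on the sphere that is \emph{zonal}, i.e., independent of $\phi$. The round sphere is the case $\chi=0$. Let $\ve=\prt_\phi$, and let $J$ be the rotation by a right angle that takes $\prt_\phi$ to $\prt_y$. The symbols $\nabla$, $\dv$, $\curl$ and $\Delta$ refer to $S$. For rotation at the rate $\mu/2>0$ the Coriolis parameter is $f=\frac\mu2\curl\ve=-\mu\rho'/\rho$. It increases from $-\mu$ to $\mu$ between the poles, and
\begin{equation}\label{eq:beta}
\nabla f=\beta J\ve,\qquad \beta:=\mu\kappa>0 .
\end{equation}
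On the round sphere $f$ is $\mu$ times the sine of the latitude and $\beta=\mu$.

In the standard shallow-atmosphere geometry \cite{WHRS}, the nonhydrostatic Boussinesq equations on $D=S\times(0,1)$ are
\begin{equation}\label{eq:bous}
\begin{aligned}
\prt_t\vu+\nabla_{\vv}\vu+\nabla p&=-\tfrac1\eps fJ\vu,
&\qquad \prt_tb+\nabla_{\vv}b&=0,\\
\alpha^2(\prt_tw+\nabla_{\vv}w)+p_z&=b,
&\dv\vu+w_z&=0,
\end{aligned}
\end{equation}
with $w=0$ on $\prt D$. Here $\vu$ and $w$ are the horizontal and vertical velocities, $\vv=(\vu,w)$, $\nabla_{\vv}=\nabla_{\vu}+w\prt_z$ is the covariant derivative, $b$ is the buoyancy, and $\alpha>0$ is the aspect ratio. The rest state is $b=\eps^{-2}\bar b(z)$, where $\bar b'=N^2$ and $N(z)$ is smooth and positive. We extend $N$ to a smooth positive function on $\mathbb R$ that is constant for large $|z|$. The Rossby and Froude numbers are both proportional to $\eps\in(0,1]$, while $S$, $\mu$, $\alpha$ and $N$ are fixed. Our basic assumption is
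\begin{equation}\label{eq:cond}
\min_{0\le z\le1}N(z)>\alpha\mu .
\end{equation}
In dimensional terms, the buoyancy frequency exceeds twice the rotation rate. In the Earth's troposphere their typical ratio is of the order of $100$.

\paragraph{Spaces and norms}
Define the scaled displacement $\eta$ by $b=\eps^{-2}\bar b(z-\eps\eta)$, and set $U=(\vu,w,\eta)$. We use the inner product
\[
\ip{U}{U'}=\int_D\vu\cdot\vu'+\alpha^2ww'+N^2\eta\eta',
\]
with norm $\|\cdot\|$. Let $\cH$ be the space of $L^2$ triples with $\dv\vu+w_z=0$ in $D$ and $w=0$ on $\prt D$. The orthogonal projection $\bP$ onto $\cH$ acts by subtracting a \emph{gradient} $(\nabla p,\alpha^{-2}p_z,0)$. By Taylor's formula, \eqref{eq:bous} is equivalent to
\begin{equation}\label{eq:main}
\prt_tU=\tfrac1\eps LU+\bP Z_\eps(U),
\end{equation}
where
\begin{align}
LU&=\bP\big(-fJ\vu,\,-\alpha^{-2}N^2\eta,\,w\big),\label{eq:L}\\
Z_\eps(U)&=-\nabla_{\vv}U+\Big(0,\ \alpha^{-2}\eta^2\!\int_0^1(1-\theta)(N^2)'(z-\theta\eps\eta)\,d\theta,\ 0\Big).\label{eq:Z}
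\end{align}
The operator $L$ is antisymmetric on $\cH$ and bounded on each $\cH\cap H^k$. Define
\begin{gather*}
\cX^1=\{U\in\cH\cap H^1:\eta|_{\prt D}=0\},\qquad
\cX^2=\{U\in\cX^1\cap H^2:\vu_z|_{\prt D}=0\},\\
\cX^3=\{U\in\cX^2\cap H^3:\eta_{zz}|_{\prt D}=0\}.
\end{gather*}
Boundary conditions of this type are customary for stratified flow between rigid lids \cite{BB,DLS}. They hold, for example, if $U\in\cH$ is smooth and vanishes near $\prt D$, and they impose no relation on the interior values of $U$.

\begin{theorem}[Uniform existence]\label{thm:unif}
Assume \eqref{eq:cond}. For every $K$ there are positive constants $T$ and $K'$ with the following property. If $0<\eps\le1$, $U_0\in\cX^3$ and $\|U_0\|_{H^3}\le K$, then \eqref{eq:main} has a unique solution $U\in C^0([0,T];\cX^3)$ with $U(0)=U_0$, and
\[
\max_{0\le t\le T}\|U(t)\|_{H^3}\le K'.
\]
\end{theorem}

\begin{theorem}[Failure for weak stratification]\label{thm:fail}
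Suppose that $\min_{[0,1]}N<\alpha\mu$. Then there is a smooth $U_0\in\cX^3$ such that for no $T>0$ and no sequence $\eps\to0$ does \eqref{eq:main} have solutions with initial value $U_0$ that are bounded in $L^\infty([0,T];H^3)$ uniformly in $\eps$.
\end{theorem}

\begin{remark}
The borderline case $\min N=\alpha\mu$ is not treated. No uniformity is claimed in the hydrostatic limit $\alpha\to0$.
\end{remark}

Let $\Pi_0$ be the orthogonal projection onto $\ker L$. By Lemma~\ref{lem:null} below, this null space consists of zonal flows in thermal wind balance. Define
\begin{align}
B(U,U')&=\bP\Big[-\nabla_{\vv}U'+\big(0,\tfrac12\alpha^{-2}(N^2)'\eta\eta',0\big)\Big],\notag\\
\Bb(V,V')&=\lim_{\ell\to\infty}\frac1\ell\int_0^\ell e^{-\tau L}B(e^{\tau L}V,e^{\tau L}V')\,d\tau.\label{eq:Bbar}
\end{align}

\begin{theorem}[Convergence]\label{thm:conv}
Assume \eqref{eq:cond}. Let $U^\eps_0$ be bounded in $\cX^3$ and tend to $U_0$ in $L^2$ as $\eps\to0$. Let $[0,T]$ be any interval on which the corresponding solutions $U^\eps$ are uniformly bounded in $\cX^3$. Then
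\begin{equation}\label{eq:avg}
\prt_tV=\Bb(V,V),\qquad V(0)=U_0
\end{equation}
has a unique solution in $L^\infty([0,T];\cX^3)$, and
\[
U^\eps-e^{tL/\eps}V\to0\quad\text{in $C^0([0,T];H^s)$ for all $s<3$.}
\]
Moreover $\Pi_0V(t)\equiv\Pi_0U_0$, and $U^\eps$ tends weak-$*$ in $L^\infty([0,T];H^3)$ to the stationary zonal flow $\Pi_0U_0$. If $LU_0=0$ then $V\equiv U_0$.
\end{theorem}

\paragraph{Resonances}
Write $\cH=\cH_b\oplus\cH_c$. The \emph{barotropic} space $\cH_b$ consists of the triples $(\vu,0,0)$ with $\vu$ independent of $z$, and the \emph{baroclinic} space $\cH_c$ of those for which $\int_0^1\vu\,dz=0$. We call the projection of $U$ onto $\cH_b$ its vertical mean. Under \eqref{eq:cond}, Lemma~\ref{lem:M} shows that the complexification of each of these spaces has an orthonormal basis of \emph{modes}. A mode is a smooth $\Phi$ with $L\Phi=i\omega\Phi$ whose dependence on $\phi$ is $e^{im\phi}$. Let $\Sigma_b$ and $\Sigma_c$ be the sets of nonzero frequencies $\omega$ in the two spaces. Both are symmetric about zero. We consider two conditions.
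\begin{enumerate}
\item[(R1)] $\Sigma_b\cap\Sigma_c=\emptyset$, and $\omega_1+\omega_2+\omega_3\ne0$ whenever $\omega_1\in\Sigma_c$ and $\omega_2,\omega_3\in\Sigma_b\cup\Sigma_c$.
\item[(R2)] No three barotropic modes with nonzero frequencies satisfy both $\omega_1+\omega_2+\omega_3=0$ and $m_1+m_2+m_3=0$.
\end{enumerate}
Condition (R2) depends only on $S$.

\begin{theorem}[Long-time existence]\label{thm:long}
Assume \eqref{eq:cond}, let the initial data be as in Theorem~\ref{thm:conv}, and let $T>0$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $LU_0=0$;
\item[(b)] \textup{(R1)} holds and the vertical mean of $U_0$ is zonal;
\item[(c)] \textup{(R1)} and \textup{(R2)} hold;
\item[(d)] \textup{(R1)} holds, and the two-dimensional problem obtained by replacing $U_0$ in \eqref{eq:avg} by its vertical mean has a solution in $L^\infty([0,T];\cH_b\cap H^3)$.
\end{enumerate}
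Then for all sufficiently small $\eps$ the solutions $U^\eps$ exist on $[0,T]$ and are uniformly bounded there in $\cX^3$. In particular, in cases \textup{(a)}--\textup{(c)} the lifespan tends to infinity as $\eps\to0$.
\end{theorem}

\begin{theorem}[Absence of resonances]\label{thm:generic}
\leavevmode
\begin{enumerate}
\item Fix $S$, $\mu$ and any $n\in C^\infty([0,1])$, and let $N^2=n+s$. Then \textup{(R1)} holds for almost every pair $(s,\alpha)$ for which \eqref{eq:cond} holds.
\item Condition \textup{(R2)} holds for a residual set, in the $C^\infty$ topology, of the positively curved metrics \eqref{eq:metric}.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Taking $n=0$ covers almost every constant stratification and aspect ratio.
\item Bounded subsets of $\cX^3$ are precompact in $L^2$. Hence in case (c) the required smallness of $\eps$ depends on the data only through their $H^3$ norm.
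\item On the round sphere the barotropic frequencies are $\mu m/(l(l+1))$, and (R2) is false. For instance, $\frac4{12\cdot13}+\frac5{14\cdot15}=\frac9{13\cdot14}$. We do not know whether the two-dimensional problem in (d) then always has global solutions.
\end{enumerate}
\end{remark}

\section{The Large Operator and a Commuting Differential Operator}\label{sec:operators}

\paragraph{Large operator and its null space}
The equation $\prt_\tau U=LU$ means that for some $p$
\begin{equation}\label{eq:lin}
\vu_\tau=-fJ\vu-\nabla p,\qquad \alpha^2w_\tau=-N^2\eta-p_z,\qquad \eta_\tau=w .
\end{equation}
Define
\begin{equation}\label{eq:Yq}
Y=\vu_z-\alpha^2\nabla w+\alpha^2fJ\nabla\eta,\qquad q=\curl\vu-f\eta_z,\qquad d=N^2-\alpha^2f^2 .
\end{equation}
Condition \eqref{eq:cond} says that $d>0$ on $\overline D$. It is not needed in the next two lemmas.

\begin{lemma}\label{lem:Yq}
Solutions of $\prt_\tau U=LU$ in $\cH\cap H^1$ satisfy
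\begin{equation}\label{eq:Yqt}
Y_\tau+fJY=d\,\nabla\eta,\qquad q_\tau=-\beta\,\vu\cdot J\ve .
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ is independent of $z$ and $N$ depends only on $z$, \eqref{eq:lin} gives
\[
Y_\tau=-fJ\vu_z+N^2\nabla\eta+\alpha^2fJ\nabla w=-fJ\big(Y-\alpha^2fJ\nabla\eta\big)+N^2\nabla\eta .
\]
This is the first equation, because $J^2=-1$. Also $\curl\vu_\tau=-\dv(f\vu)=-\vu\cdot\nabla f+fw_z$ by \eqref{eq:Jid}, and the second equation follows from \eqref{eq:beta}.
\end{proof}

\begin{lemma}\label{lem:null}
The smooth elements of $\ker L$ are the triples
\[
\Phi_G=\big(-J\nabla G_f,\ 0,\ N^{-2}\prt_z(fG_f-G)\big),
\]
where $G\in C_c^\infty(\mathbb R^2)$ and its partial derivatives are evaluated at $(f,z)$. For $U\in\cX^1$,
\begin{equation}\label{eq:pair}
\ip{U}{\Phi_G}=\int_DG_f\,q-G_z\,\eta .
\end{equation}
\end{lemma}

\begin{proof}
The triple $\Phi_G$ is a stationary solution of \eqref{eq:lin} with $p=G-fG_f$. Conversely, let $\Phi=(\vu,w,\eta)$ be smooth with $L\Phi=0$. Then $w=0$, so $\dv\vu=0$ and $\vu=-J\nabla\psi$ with $\psi$ smooth. By \eqref{eq:Yqt}, $\vu\cdot J\ve=0$, so $\psi$ is zonal. The only critical points of $f$ are the poles, and they are nondegenerate by \eqref{eq:beta}. Whitney's theorem on even functions therefore shows that $\psi$ is a smooth function of $(f,z)$. Choose $G$ with $G_f=\psi$. Then $\Phi-\Phi_G=(0,0,\eta')$, and $\nabla\eta'=0$ by \eqref{eq:Yqt}. So $\eta'$ can be removed by adding a function of $z$ to $G$. Formula \eqref{eq:pair} is an integration by parts.
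\end{proof}

\paragraph{Two conserved quadratic forms}
For the rest of this section assume \eqref{eq:cond}. For any triple in $H^1$ set
\begin{align}
Q_1(U)&=\int_D\frac{|Y|^2}{d}+\alpha^2|\nabla\eta|^2+\eta_z^2,\label{eq:Q1}\\
Q_2(U)&=\int_D\frac{q^2}{\beta}-2\eta_z\,\ve\cdot\vu+2\alpha^2w\,\ve\cdot\nabla\eta .\label{eq:Q2}
\end{align}
Let $Q=Q_1+Q_2$, and let $Q(U,U')$ be the associated symmetric bilinear form. We will use the identity
\begin{equation}\label{eq:null}
\int_D\eta_z\,\ve\cdot\nabla p-p_z\,\ve\cdot\nabla\eta=0\qquad\text{if }\eta|_{\prt D}=0,
\end{equation}
which follows by integrating by parts in $z$ and in $\phi$.

\begin{lemma}\label{lem:cons}
The group $e^{\tau L}$ maps $\cX^1$ onto itself and preserves $Q_1$ and $Q_2$.
\end{lemma}

\begin{proof}
The last component of $LU$ is $w$, which vanishes on $\prt D$. Hence $L$ is bounded on $\cX^1$, which gives the first statement. By \eqref{eq:Yqt} and $Y\cdot JY=0$,
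\[
\frac12\frac{d}{d\tau}Q_1=\int_DY\cdot\nabla\eta+\alpha^2\nabla\eta\cdot\nabla w+\eta_zw_z
=\int_D\vu_z\cdot\nabla\eta+\eta_zw_z .
\]
Since $\eta|_{\prt D}=0$, the last expression equals $\int_D\eta_z(\dv\vu+w_z)=0$.

Next let $I=\int_D\eta_z\,\ve\cdot\vu-\alpha^2w\,\ve\cdot\nabla\eta$. In $dI/d\tau$ the pressure terms cancel by \eqref{eq:null}, and the terms $N^2\eta\,\ve\cdot\nabla\eta$ and $w\,\ve\cdot\nabla w$ integrate to zero in $\phi$. What remains is
\[
\frac{dI}{d\tau}=\int_Df\eta_z\,\vu\cdot J\ve-(\dv\vu)\,\ve\cdot\vu=-\int_Dq\,\vu\cdot J\ve,
\]
where \eqref{eq:killing} was used in the last step. By \eqref{eq:Yqt}, the right side equals $\frac12\frac d{d\tau}\int_Dq^2/\beta$.
\end{proof}

\paragraph{Modified Laplacian operator}
Define the second-order differential operator
\begin{equation}\label{eq:M}
MU=\begin{pmatrix}
-\prt_z(Y/d)-J\nabla(q/\beta)-\eta_z\ve\\[3pt]
\dv(Y/d)+\ve\cdot\nabla\eta\\[3pt]
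N^{-2}\Big[\alpha^2\dv(fJY/d)-\alpha^2\Delta\eta-\eta_{zz}+fq_z/\beta+\ve\cdot(\vu_z-\alpha^2\nabla w)\Big]
\end{pmatrix}.
\end{equation}
For a gradient, $\eta$, $Y$, $q$ and $\vu_z-\alpha^2\nabla w$ all vanish. Hence
\begin{equation}\label{eq:MP}
M\bP=M\quad\text{on smooth triples.}
\end{equation}

\begin{lemma}\label{lem:M}
\leavevmode
\begin{enumerate}
\item The operator $M$ with domain $\cX^2$ is self-adjoint on $\cH$ and bounded below, and has compact resolvent. Its form is $Q$, with form domain $\cX^1$, and its eigenfunctions are smooth.
\item $\cX^3=\{U\in\cX^2:MU\in\cX^1\}$. If $c$ is large enough, then
\begin{equation}\label{eq:E}
E(U):=Q(MU)+c\|U\|^2
\end{equation}
is equivalent to $\|U\|_{H^3}^2$ on $\cX^3$.
\item $M$ commutes with $L$. The group $e^{\tau L}$ preserves $E$ and is uniformly bounded on each $\cX^k$. The complexifications of $\cH_b$ and $\cH_c$ have orthonormal bases of modes that are also eigenfunctions of $M$.
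\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cV$ be the space of $H^1$ triples with $w=\eta=0$ on $\prt D$, with no condition on the divergence. Set $\widetilde Q(U)=Q(U)+\int_D(\dv\vu+w_z)^2$. Since $d$ and $\beta$ are positive, the squares in $\widetilde Q$ control the first derivatives of $\eta$ in $L^2$. By \eqref{eq:Yq} they then also control $\vu_z-\alpha^2\nabla w$ and $\curl\vu$. The remaining terms of $Q_2$ are of lower order. So \eqref{eq:gaffney} gives
\begin{equation}\label{eq:coercive}
\widetilde Q(U)\ge c_0\|U\|_{H^1}^2-C\|U\|^2\qquad\text{for }U\in\cV,
\end{equation}
with $c_0>0$. In particular, $Q$ on $\cX^1$ is the form of a self-adjoint operator $M_0$ on $\cH$ that is bounded below and has compact resolvent.

Suppose that $M_0U=F$ with $F\in\cH\cap H^k$. Any $U'\in\cV$ is the sum of $\bP U'\in\cX^1$ and a gradient. The form $Q(U,\cdot)$ vanishes on gradients by \eqref{eq:null}, and so does $\ip F\cdot$. Thus $\widetilde Q(U,U')=\ip F{U'}$ for all $U'\in\cV$, and \eqref{eq:elliptic} shows that $U\in H^{k+2}$.

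For $U\in\cX^1\cap H^2$ and $U'\in\cV$, integration by parts yields
\[
Q(U,U')=\ip{MU}{U'}+\int_S\Big[\frac{\vu_z\cdot\vu'}{d}\Big]_{z=0}^{z=1},
\]
because $Y=\vu_z$ on $\prt D$. Hence $M_0U=F$ implies that $MU=F$ and $U\in\cX^2$. The same formula shows that every $U\in\cX^2$ lies in the domain of $M_0$. So $M_0=M$, and the eigenfunctions are smooth by iterating \eqref{eq:elliptic}.

(2) By \eqref{eq:elliptic}, an element $U$ of $\cX^2$ has $MU\in H^1$ if and only if $U\in H^3$. In that case $w$, $\eta$, $\vu_z$, $Y$ and their horizontal derivatives vanish on $\prt D$, and $q_z=-f\eta_{zz}$ there. The trace of the last component of $MU$ is therefore $-N^{-2}(1+f^2/\beta)\eta_{zz}$. This identifies $\cX^3$ as the form domain of $M^3$. Choose $c$ so that $M^3+c\ge1$. The equivalence of norms then follows from \eqref{eq:coercive} and \eqref{eq:elliptic}.

(3) By Lemma~\ref{lem:cons}, the unitary group $e^{\tau L}$ preserves the form of $M$, so it commutes with $M$. The bounds follow from (1) and (2). Rotations about the axis commute with both operators. So does the projection onto $\cH_b$, since $L\cH_b\subset\cH_b$ and $Q$ has no cross terms between $\cH_b$ and $\cH_c$. These commuting operators can be diagonalized together on each finite-dimensional eigenspace of $M$.
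\end{proof}

\begin{remark}
If the part of $M$ that comes from $Q_1$ acts on a mode as multiplication by $\lambda$, then \eqref{eq:Yqt} and \eqref{eq:M} give $\eta_{zz}+\lambda(N^2-\alpha^2\omega^2)\eta=0$. Thus $\lambda$ is the classical separation constant of tidal theory \cite{Ec}. The point of \eqref{eq:M} is that this constant is the eigenvalue of a differential operator that does not involve the frequency.
\end{remark}

\section{Uniform Bound}\label{sec:unif}

Let $P_R$ be the spectral projection of $M$ for $(-\infty,R]$. Its range is a finite-dimensional space of smooth elements of $\cX^3$ that is invariant under $L$.

\begin{lemma}\label{lem:energy}
Assume \eqref{eq:cond}. There is a continuous nondecreasing function $\Gamma$ such that
\begin{equation}\label{eq:energy}
2\left|\ip{\bP Z_\eps(U)}{(M^3+c)U}\right|\le\Gamma(\|U\|_{C^1})\,E(U)
\end{equation}
for all $0\le\eps\le1$, all $R$, and all $U$ in the range of $P_R$.
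\end{lemma}

\begin{proof}
We first check that $\bP Z_\eps(U)\in\cX^3$. Write $Z_\eps(U)=Z=(Z^u,Z^w,Z^\eta)$. On $\prt D$ we have $w=\eta=\eta_{zz}=0$ and $\vu_z=0$, and hence also $w_{zz}=-\dv\vu_z=0$. Therefore $Z^w=Z^\eta=0$ on $\prt D$, and every term in
\begin{align*}
-\prt_zZ^u&=\nabla_{\vu_z}\vu+\nabla_{\vu}\vu_z+w_z\vu_z+w\vu_{zz},\\
-\prt_z^2Z^\eta&=\vu_{zz}\cdot\nabla\eta+2\vu_z\cdot\nabla\eta_z+\vu\cdot\nabla\eta_{zz}+w_{zz}\eta_z+2w_z\eta_{zz}+w\eta_{zzz}
\end{align*}
vanishes there. The gradient subtracted by $\bP$ has $p_z=\alpha^2Z^w=0$ on $\prt D$, so also $\prt_z\nabla p=0$ there. Hence $\bP Z\in\cX^3$.

Let $W=MU$, and write $Z=-\nabla_{\vv}U+F$. By Lemma~\ref{lem:M} and \eqref{eq:MP},
\[
\ip{\bP Z}{M^3U}=Q(MZ,W)=-Q(\nabla_{\vv}W,W)+Q\big(MF-[M,\nabla_{\vv}]U,\,W\big).
\]
Since $\nabla_{\vv}$ has a scalar principal symbol, the commutator is of second order in $U$. It and its first derivatives are sums of smooth coefficients times products $\prt^j\vv\,\prt^kU$ with $j,k\le3$ and $j+k\le4$. By \eqref{eq:moser}, its $H^1$ norm is at most $C\|U\|_{C^1}\|U\|_{H^3}$. By \eqref{eq:Z} and the composition estimate in the appendix, $\|MF\|_{H^1}\le C(\|\eta\|_{C^0})\|\eta\|_{H^3}$, uniformly in $\eps$.

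For the remaining term write $Q(W)=\int_Da(\mathcal JW,\mathcal JW)$. Here $\mathcal JW$ consists of $W$ and its first covariant derivatives, and $a$ is a smooth symmetric bilinear form. We have
\[
|\mathcal J\nabla_{\vv}W-\nabla_{\vv}\mathcal JW|\le C\|\vv\|_{C^1}|\mathcal JW|.
\]
Since $\vv$ is divergence free and tangent to $\prt D$,
\[
2\int_Da(\nabla_{\vv}\mathcal JW,\mathcal JW)=-\int_D(\nabla_{\vv}a)(\mathcal JW,\mathcal JW).
\]
Hence $|Q(\nabla_{\vv}W,W)|\le C\|U\|_{C^1}\|U\|_{H^3}^2$. Finally, $|\ip ZU|\le C(\|U\|_{C^1})\|U\|^2$ directly from \eqref{eq:Z}. The lemma now follows from the equivalence of $E$ and the squared $H^3$ norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Let $U_R$ solve the system of ordinary differential equations
\[
\prt_tU_R=\tfrac1\eps LU_R+P_R\bP Z_\eps(U_R),\qquad U_R(0)=P_RU_0 .
\]
The large term does not contribute to the derivative of $E(U_R)=\ip{(M^3+c)U_R}{U_R}$, because $L$ is antisymmetric and commutes with $M$. So by Lemma~\ref{lem:energy},
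\begin{equation}\label{eq:gal}
\Big|\frac d{dt}E(U_R)\Big|\le\Gamma(\|U_R\|_{C^1})\,E(U_R).
\end{equation}
Since $H^3(D)\subset C^1(\overline D)$, this bounds $U_R$ in $H^3$ on an interval $[-T,T]$. Both $T$ and the bound depend on $K$ but not on $R$ or $\eps$.

For fixed $\eps$, $\prt_tU_R$ is bounded in $L^2$. By Ascoli's theorem and interpolation, a subsequence converges in $C^0([-T,T];H^s)$ for $s<3$, and hence in $C^0([-T,T];C^1)$. The limit $U$ solves \eqref{eq:main}, obeys the same bound, and is weakly continuous with values in $\cX^3$. Integration by parts gives
\begin{equation}\label{eq:uniq}
\ip{Z_\eps(U)-Z_\eps(U')}{U-U'}\le C\big(\|U\|_{H^3}+\|U'\|_{H^3}\big)\,\|U-U'\|^2
\end{equation}
for $U,U'\in\cX^3$ and $0\le\eps\le1$, where $C(\cdot)$ is a nondecreasing function. So the solution is unique.

Integrate \eqref{eq:gal} and let $R\to\infty$. By uniqueness the construction can be restarted at any time, so
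\begin{equation}\label{eq:tame}
E(U(t))\le E(U(t_0))\exp\Big|\int_{t_0}^t\Gamma(\|U(t')\|_{C^1})\,dt'\Big|
\end{equation}
on any interval on which the solution is bounded in $\cX^3$. Thus $E(U(t))$ is continuous. Together with weak continuity, this shows that $U\in C^0([0,T];\cX^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Choose $z_0\in(0,1)$ with $N(z_0)<\alpha\mu$. If $N$ is not constant on $[0,1]$, we can and do require $N'(z_0)\ne0$. Choose $x_0\in S$ with $\alpha f(x_0)=N(z_0)$. This point is not a pole. Let $U_0=(h(z)\ve,0,0)$, where $h\in C_c^\infty(0,1)$ and $h'(z_0)\ne0$. The corresponding field $Y_0=h'\ve$ is nonzero at $(x_0,z_0)$.

Suppose that solutions $U^\eps$ were uniformly bounded in $H^3$ on $[0,T]$. Then \eqref{eq:main} would give $\|U^\eps(\eps\tau)-e^{\tau L}U_0\|\le C\eps\tau$. Letting $\eps\to0$, we would find that $U(\tau)=e^{\tau L}U_0$ is bounded in $H^3$ for all $\tau\ge0$. By \eqref{eq:Yqt},
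\begin{equation}\label{eq:rot}
Y(\tau)=e^{-\tau fJ}Y_0\qquad\text{at every point where }d=0 .
\end{equation}

If $N'(z_0)\ne0$, the set $\{d=0\}$ contains a curve through $(x_0,z_0)$ along which $f$ is strictly monotone. The fields \eqref{eq:rot} are not equicontinuous on that curve. This contradicts the boundedness of $Y(\tau)$ in $H^2\subset C^{1/2}$.

If $N$ is constant, let $\omega=N/\alpha=f(x_0)$. By the mean ergodic theorem, the averages $\ell^{-1}\int_0^\ell e^{-i\omega\tau}U(\tau)\,d\tau$ converge in $L^2$, and hence weakly in $H^3$, to some $\Phi$ with $L\Phi=i\omega\Phi$. By \eqref{eq:rot}, the field $Y$ of $\Phi$ has the nonzero value $\frac12(Y_0+iJY_0)$ at $(x_0,z_0)$. On the other hand, \eqref{eq:lin} shows that the components of $\Phi$ satisfy $p_z=(\alpha^2\omega^2-N^2)\eta=0$, and therefore $(i\omega+fJ)\vu_z=0$. So $\vu_z=0$ where $f^2\ne\omega^2$, and hence everywhere. Then $w_{zz}=0$, which gives $w=0$, $\eta=0$ and $Y=0$. This is a contradiction.
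\end{proof}

\section{Convergence}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The map $B$ is bounded from $\cX^2\times\cX^2$ to $\cH$, and $e^{\tau L}$ is uniformly bounded on $\cX^2$. For two modes with frequencies $\omega_1$ and $\omega_2$, the mean ergodic theorem shows that the limit \eqref{eq:Bbar} exists and that
\begin{equation}\label{eq:res}
\Bb(\Phi_1,\Phi_2)\text{ is the projection of $B(\Phi_1,\Phi_2)$ onto }\ker\big(L-i(\omega_1+\omega_2)\big).
\end{equation}
Finite sums of modes are dense in $\cX^2$. So $\Bb$ is well defined and bounded from $\cX^2\times\cX^2$ to $\cH$. Since $B(U,U)=\bP Z_0(U)$, averaging \eqref{eq:uniq} with $\eps=0$ along the group shows that \eqref{eq:avg} has at most one solution in $L^\infty([0,T];\cX^3)$.

Let $V^\eps=e^{-tL/\eps}U^\eps$. By Lemma~\ref{lem:M} it is bounded in $\cX^3$, and
\begin{equation}\label{eq:filtered}
\prt_tV^\eps=e^{-tL/\eps}B\big(e^{tL/\eps}V^\eps,e^{tL/\eps}V^\eps\big)+O(\eps)\qquad\text{in }\cH .
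\end{equation}
By Ascoli's theorem, a subsequence converges in $C^0([0,T];\cX^2)$ to some $V\in L^\infty([0,T];\cX^3)$. In the time integral of \eqref{eq:filtered} we may replace $V^\eps$ by $V$, and then $V$ by a step function close to it in $\cX^2$. The errors are small uniformly in $\eps$. On each step \eqref{eq:Bbar} applies, and it follows that $V$ solves \eqref{eq:avg}. By uniqueness the whole family converges. Thus $U^\eps-e^{tL/\eps}V$ tends to zero in $L^2$ and is bounded in $H^3$, so it tends to zero in $H^s$ for $s<3$. Expanding $V$ in modes also shows that $U^\eps\to\Pi_0V$ weak-$*$.

To show that $\Pi_0V$ is constant we use Ertel's theorem. The function $r=z-\eps\eta$ is transported by $\vv$. So is the potential vorticity, which is the derivative of $r$ along the absolute vorticity vector. Multiplied by $\eps$, the potential vorticity is $f+\eps q+\eps^2q_2$, where $q_2$ is a fixed quadratic expression in $U^\eps$ and its first derivatives. Since the flow preserves volume,
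\[
\int_DG\big(f+\eps q+\eps^2q_2,\,z-\eps\eta\big)
\]
is independent of time for every $G\in C_c^\infty(\mathbb R^2)$. Expanding in $\eps$ and using \eqref{eq:pair} and the uniform $C^1$ bound gives
\[
\ip{U^\eps(t)-U^\eps(0)}{\Phi_G}=O(\eps).
\]
By Lemmas~\ref{lem:null} and~\ref{lem:M}, the $\Phi_G$ are dense in $\ker L$. Hence $\Pi_0V(t)=\Pi_0U_0$.

By Theorem~\ref{thm:unif}, this conclusion applies on some time interval to every $U_0\in\cX^3$. Differentiating it at $t=0$ yields the identity
\begin{equation}\label{eq:nonacc}
\Pi_0\Bb(V,V)=0\qquad\text{for all }V\in\cX^3 .
\end{equation}
If $LU_0=0$, then $\Bb(U_0,U_0)\in\ker L$ by its definition, so it vanishes by \eqref{eq:nonacc}. In that case $V\equiv U_0$.
\end{proof}

\section{Resonances and Long-Time Existence}\label{sec:long}

\begin{lemma}\label{lem:global}
In each case of Theorem~\ref{thm:long}, equation \eqref{eq:avg} has a solution in $L^\infty([0,T];\cX^3)$.
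\end{lemma}

\begin{proof}
In case (a) the solution is constant, as was just shown.

In cases (b) and (c), let $V_R$ solve $\prt_tV_R=P_R\Bb(V_R,V_R)$ with $V_R(0)=P_RU_0$. By \eqref{eq:nonacc}, $V_R=A+W(t)$, where $A=P_R\Pi_0U_0$ is constant and $W$ is a sum of modes with nonzero frequencies.

In case (b), $W$ remains in $\cH_c$. Indeed, the null modes in $\cH_b$ are exactly the zonal ones, so $W(0)\in\cH_c$. By (R1), no sum of two elements of $\Sigma_c\cup\{0\}$ lies in $\Sigma_b$. So by \eqref{eq:res}, the space $\ker L+\cH_c$ is invariant under the equation for $V_R$.

Let $\mathcal T$ be the symmetric trilinear form on finite sums of modes defined by
\[
\mathcal T(U,U,U)=2\ip{B(U,U)}{(M^3+c)U}.
\]
Lemma~\ref{lem:energy} with $\eps=0$ bounds this cubic form on the real unit sphere of $H^3$. By homogeneity and polarization,
\[
|\mathcal T(U_1,U_2,U_3)|\le C\|U_1\|_{H^3}\|U_2\|_{H^3}\|U_3\|_{H^3},
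\]
with $C$ independent of $R$. Put $W_\tau=e^{\tau L}W$. Since $e^{\tau L}$ commutes with $M$,
\[
\frac d{dt}E(V_R)=\lim_{\ell\to\infty}\frac1\ell\int_0^\ell\mathcal T(A+W_\tau,A+W_\tau,A+W_\tau)\,d\tau .
\]
The mean of $\mathcal T(W_\tau,W_\tau,W_\tau)$ is a sum over triples of modes of $W$ whose frequencies add up to zero. Since $\mathcal T$ is invariant under rotations, their wave numbers $m$ must add up to zero as well. In case (b) there are no such triples by (R1), and in case (c) there are none by (R1) and (R2). Every other term contains a factor $A$. Since $E(A)+E(W_\tau)=E(V_R)$ and $E(A)\le E(U_0)$, we obtain
\[
\frac d{dt}E(V_R)\le C\,E(U_0)^{1/2}E(V_R).
\]
So $V_R$ is bounded in $\cX^3$ on $[0,T]$ uniformly in $R$. A subsequence converges in $C^0([0,T];\cX^2)$ to a solution of \eqref{eq:avg}.

In case (d), write $\Pi_0U_0=A_b+A_c$ with $A_b\in\cH_b$ and $A_c\in\cH_c$. By \eqref{eq:nonacc}, the given two-dimensional solution has the form $A_b+W_b(t)$ with $\Pi_0W_b=0$. Case (b), applied to the initial value $U_0-W_b(0)$, gives a solution $A_b+A_c+W_c(t)$ with $W_c\in\cH_c$ and $\Pi_0W_c=0$. We claim that $A_b+A_c+W_b+W_c$ solves \eqref{eq:avg}. Since $\Bb(A_b,A_b)=0$, it suffices to show that
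\[
\Bb(W_b,A_c+W_c)=0=\Bb(A_c+W_c,W_b).
\]
Integration in $z$ shows that $B(U,U')\in\cH_c$ whenever one argument is barotropic and the other is baroclinic. By (R1), the sum of an element of $\Sigma_b$ and an element of $\Sigma_c\cup\{0\}$ never lies in $\Sigma_c\cup\{0\}$. So both terms vanish by \eqref{eq:res}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Let $V$ be the solution from Lemma~\ref{lem:global}. By Lemma~\ref{lem:M}, the number
\[
\Lambda=1+\sup\big\{\|e^{\tau L}V(t)\|_{C^1}:\tau\in\mathbb R,\ 0\le t\le T\big\}
\]
is finite. Let $T_\eps$ be the supremum of the times $t\le T$ such that $U^\eps$ exists in $\cX^3$ on $[0,t]$ and $\|U^\eps\|_{C^1}\le\Lambda$ there. Since $U^\eps_0\to U_0$ in $C^1$, we have $T_\eps>0$ for small $\eps$. By \eqref{eq:tame}, $U^\eps$ is bounded in $\cX^3$ on $[0,T_\eps)$ uniformly in $\eps$. Theorem~\ref{thm:unif} then continues it, with a uniform bound, to $[0,T_\eps+\delta]$, where $\delta>0$ is independent of $\eps$.

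Suppose that $T_\eps<T$ along a sequence $\eps\to0$. We may assume that $T_\eps\to T_*$. Theorem~\ref{thm:conv} applies on $[0,\min(T,T_*+\delta/2)]$. Taking $s>5/2$ there shows that $\|U^\eps\|_{C^1}\le\Lambda-\frac12$ on that interval for small $\eps$. This contradicts the definition of $T_\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
(1) We use the parameters $(s,\sigma)$, where $\sigma=\alpha^2$. The spaces $\cH_c$ and $\cX^1$ and the countable set $\Sigma_b$ do not depend on them. The inner product and the form $Q$ depend on them analytically, and hence so does the resolvent of $M$ on $\cH_c$.

Fix a parameter value and a number $R$ that is not an eigenvalue of $M$. In a neighborhood of that value, the range of $P_R$ in $\cH_c$ has an orthonormal basis that depends analytically on the parameters. In that basis $-iL$ is an analytic family of Hermitian matrices. Its eigenvalues, listed in increasing order, are locally Lipschitz functions of $(s,\sigma)$. We call these the baroclinic frequency functions. Countably many such neighborhoods and values of $R$ account for all elements of $\Sigma_c$ at all parameter values.

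We compute the derivative of a baroclinic frequency function $\omega$ in a direction $(\dot s,\dot\sigma)$, at a point where it is differentiable and positive. By Rellich's theorem \cite[Chapter II, \S6]{Ka}, the eigenvalues and eigenvectors can be chosen analytic along the line in that direction. So $\dot\omega$ is the derivative of one of the analytic branches through $\omega$. Its normalized eigenvector $\Phi=(\vu,w,\eta)$ satisfies
\[
\int_D-fJ\vu\cdot\overline{\vu'}+N^2\big(w\overline{\eta'}-\eta\overline{w'}\big)
=i\omega\int_D\vu\cdot\overline{\vu'}+\sigma w\overline{w'}+N^2\eta\overline{\eta'}
\]
for all $(\vu',w',\eta')\in\cH$. Differentiate this identity along the line, take the test triple to be $\Phi$, and use $w=i\omega\eta$. The terms containing $\dot\Phi$ cancel, and we get
\begin{equation}\label{eq:HF}
\dot\omega=\omega\,(\dot s-\omega^2\dot\sigma)\int_D|\eta|^2 .
\end{equation}
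The last integral is positive. Otherwise $\eta=w=0$, and \eqref{eq:Yqt} gives $(i\omega+fJ)\vu_z=0$. Then $\vu_z=0$, and so $\vu=0$ because $\Phi\in\cH_c$.

Both sets of frequencies are symmetric about zero. So after relabeling, any violation of (R1) has the form
\[
g:=\omega_1+\omega_2-\omega_3=0,\qquad \omega_1>0,\quad\omega_2\ge0 .
\]
Each $\omega_j$ is either a constant from $\Sigma_b\cup\{0\}$ or a positive baroclinic frequency function. At least one of them is baroclinic, and if $\omega_2=0$ then $\omega_1$ is constant. Only countably many functions $g$ arise. Suppose that one of them vanishes, with these sign conditions, on a set of positive measure. At almost every point of that set the $\omega_j$ are differentiable and $\nabla g=0$. Fix such a point.

If $\omega_1$ or $\omega_2$ is baroclinic, then both are positive and less than $\omega_3$. Take $(\dot s,\dot\sigma)=(\omega_3^2,1)$. By \eqref{eq:HF}, $\dot\omega_3=0$, while $\dot\omega_1$ and $\dot\omega_2$ are nonnegative and not both zero. So $\dot g>0$. If only $\omega_3$ is baroclinic, take $(\dot s,\dot\sigma)=(1,0)$, which gives $\dot g<0$. Either case contradicts $\nabla g=0$.

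(2) A barotropic mode has $\vu=J\nabla(\psi(y)e^{im\phi})$. By \eqref{eq:Yqt} and $f'=\beta\rho^2$,
\begin{equation}\label{eq:SL}
\omega(-\psi''+m^2\psi)=mf'\psi,\qquad f'=-\mu(\log\rho)''>0 .
\end{equation}
So $\omega$ has the sign of $m$. For $m>0$ we have $\psi\in H^1(\mathbb R)$, and $f'$ decays exponentially. Hence \eqref{eq:SL} is a compact self-adjoint eigenvalue problem. Every eigenfunction is asymptotic to a nonzero multiple of $e^{-my}$ as $y\to+\infty$, so the eigenvalues $\omega_{m,1}>\omega_{m,2}>\cdots$ are simple. They depend continuously on $\chi$ by the min-max principle.

A violation of (R2) is a relation
\[
\omega_{m_1,j_1}+\omega_{m_2,j_2}=\omega_{m_3,j_3},\qquad m_1,m_2>0,\quad m_3=m_1+m_2 .
\]
There are countably many such relations, and each defines a closed set of metrics. By Baire's theorem it suffices to show that these sets have empty interior.

At an interior point, replace $\chi$ by $\chi+\theta\xi(y)$ with $\xi\in C_c^\infty(\mathbb R)$. Take the eigenfunctions to be real, with $\int\psi'^2+m^2\psi^2=1$. Then $d\omega/d\theta=-\mu m\int\xi''\psi^2$ at $\theta=0$. Since the relation persists for every $\xi$, the function $m_1\psi_1^2+m_2\psi_2^2-m_3\psi_3^2$ is affine. It tends to zero at infinity, so it vanishes identically. That is impossible, because $\psi_3$ decays faster than $\psi_1$ as $y\to+\infty$.
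\end{proof}

\appendix
\section{Review of Standard Identities and Estimates}

\subsection{Vector fields on the surface}
For a vector field $\vu$ on $S$,
\begin{equation}\label{eq:Jid}
\curl J\vu=\dv\vu,\qquad\dv J\vu=-\curl\vu,\qquad\nabla_{\vu}\vu=\tfrac12\nabla|\vu|^2+(\curl\vu)J\vu .
\end{equation}
Since $\ve$ is a Killing field, $\dv\ve=0$ and $\vu\cdot\nabla_{\vu}\ve=0$. So $\int_S\ve\cdot\nabla_{\vu}\vu$ equals $-\int_S(\dv\vu)\,\ve\cdot\vu$. By \eqref{eq:Jid} it also equals $\int_S(\curl\vu)\,\ve\cdot J\vu$. Therefore
\begin{equation}\label{eq:killing}
\int_S(\dv\vu)\,\ve\cdot\vu=\int_S(\curl\vu)\,\vu\cdot J\ve .
\end{equation}

\subsection{Elliptic estimates}
Give $D$ the product metric in which $\prt_z$ has length $\alpha$. On the velocity, $\bP$ is then the Leray projection, which is bounded on every $H^k$. If $w|_{\prt D}=0$, the Gaffney--Friedrichs inequality reads
\begin{equation}\label{eq:gaffney}
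\|\vv\|_{H^1}\le C\big(\|\dv\vu+w_z\|_{L^2}+\|\curl\vu\|_{L^2}+\|\vu_z-\alpha^2\nabla w\|_{L^2}+\|\vv\|_{L^2}\big).
\end{equation}
See \cite[Chapter 5]{T1} for both facts.

Let $\widetilde Q$ be the integral of a quadratic form, with smooth coefficients, in $U$ and its first derivatives. Suppose that it satisfies \eqref{eq:coercive}. If $U\in\cV$, $F\in H^k$ with $k\ge0$, and $\widetilde Q(U,U')=\ip F{U'}$ for all $U'\in\cV$, then $U\in H^{k+2}$ and
\begin{equation}\label{eq:elliptic}
\|U\|_{H^{k+2}}\le C_k\big(\|F\|_{H^k}+\|U\|\big).
\end{equation}
This is the usual regularity theorem for coercive variational problems. The space $\cV$ is preserved by cutoffs and by horizontal translations in coordinate charts, so difference quotients give the tangential derivatives. The equation then gives the normal ones, because coercivity makes the coefficient matrix of $U_{zz}$ invertible.

\subsection{Product estimates}
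If $j,k\le3$ and $j+k\le4$, the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{eq:moser}
\|\prt^jU\,\prt^kU\|_{L^2}\le C\|U\|_{C^1}\|U\|_{H^3}.
\end{equation}
If $F(z,\eta)$ is smooth and $F(z,0)=0$, then $\|F(z,\eta)\|_{H^3}\le C\|\eta\|_{H^3}$. Here $C$ depends only on $\|\eta\|_{C^0}$ and on finitely many derivatives of $F$ on the corresponding bounded set. See \cite[Chapter 13]{T3}.

\end{document}
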